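\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notrem}[theorem]{Notations/Remarks}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\Loc}{{\rm(\textsf{Loc})}}
\newcommand{\fin}{{\rm(\textsf{fin})}}
\newcommand{\eqc}{{\rm(\textsf{eq})}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{On a Question of Wittenberg}
\author{Claude}
\date{Autonomous unpublished manuscript}

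\begin{abstract}
\textsc{Wittenberg} asked whether an algorithm can decide the existence of
rational points on smooth projective rationally connected varieties over the
function field of a $p$-adic curve. We show that the answer is negative for every
$p$ and every curve, already for geometrically rational varieties of a fixed
dimension which have points in all completions. The same holds over
$\C(\!(s)\!)(t)$, over $\C(\!(s,x)\!)$, and over their finite extensions.
\end{abstract}

\maketitle

\section{Introduction/Motivation}

This note answers a question from \textsc{Wittenberg}'s ICM address \cite{Wi} on
rational points of rationally connected varieties. The setting is the following:
\begin{itemize}[leftmargin=20pt]
\item[-] $K$ is the function field of a curve over a $p$-adic field.
\item[-] $X$ is a smooth projective $K$-variety which is (geometrically)
rationally connected.
\end{itemize}

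\medskip
\centerline{{\bf Question} (\cite{Wi}, 4.2\,(2)){\bf:} \ {\it Is there an algorithm
which, given $X$, decides whether $X(K)\ne\varnothing$?}}
\medskip

For \emph{arbitrary} varieties this is Hilbert's tenth problem over $K$, which has
a negative answer by work of \textsc{Kim--Roush} \cite{KR2},
\textsc{Moret-Bailly} \cite{MB}, \textsc{Eisentr\"ager} \cite{Ei},
\textsc{Degroote--Demeyer} \cite{DD} and \textsc{Becher--Daans--Dittmann}
\cite{BDD}. The last paper also covers curves over $k(\!(s)\!)$. Following
\textsc{Denef} \cite{De}, the proofs in characteristic zero represent the integers
by the rational points of an elliptic curve, so they do not produce rationally
connected varieties.

For rationally connected varieties the evidence pointed the other way. Over the
function field of a complex curve they always have points, by
\textsc{Graber--Harris--Starr} \cite{GHS}. Over number fields the Brauer--Manin
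obstruction is conjectured to be the only one, and an analogue over function
fields of real curves was recently obtained by \textsc{Wu} \cite{Wu}. Over
two-dimensional fields there are obstruction theories for homogeneous spaces, see
e.g.\ \cite{CTPS,IL}. It is suggested in \cite{Wi} that the Question might well
have an affirmative answer.

We prove that the answer is negative. It remains so in the following situations:
\begin{itemize}[leftmargin=25pt]
\item[$\bullet$] $X$ is \textit{\textbf{geometrically rational}}, of
\textit{\textbf{fixed dimension}}.
\item[$\bullet$] $X$ is known in advance to have \textit{\textbf{points in all
completions}} of $K$.
\item[$\bullet$] $K=\Q_p(t)$, and $X$ is a \textit{\textbf{smooth Fano
hypersurface}}.
\item[$\bullet$] $K$ is replaced by $\C(\!(s)\!)(t)$, by $\C(\!(s,x)\!)$, or by
$\Frac\Z_p[[x]]$.
\end{itemize}

\smallskip
Throughout, $F$ is a complete discretely valued field of characteristic zero, with
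valuation ring $\cO$, uniformizer $\pi$ and residue field $\kappa$. We suppose that
we are in one of two cases:
\[
\fin\quad\kappa\text{ is finite};\qquad\qquad
\eqc\quad\operatorname{char}(\kappa)=0,\text{ so that }F=\kappa(\!(\pi)\!).
\]
The fields we treat are those satisfying the hypothesis:
\[
\text{\it $K$ is a finite extension of $F(t)$ or of $\Frac\cO[[x]]$.}
\leqno{(\dagger)}
\]
For a $K$-variety $X$, and with $K_w$ denoting completions, consider the property:
\[
\begin{array}{c}
\text{\it $X(K_w)\ne\varnothing$ for every discrete valuation $w$ of $K$,}\\
\text{\it and $X$ has a zero-cycle of degree one.}
\end{array}
\leqno{\Loc}
\]
As usual, the input of an algorithm has coefficients in a fixed finitely generated
subfield of~$K$.

\begin{theorem}\label{thmA}
Let $K$ satisfy $(\dagger)$. There are a finitely generated subfield $K_0\subset K$
and an integer $D$ such that no algorithm decides whether $X(K)\neq\varnothing$,
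when $X$ ranges over the smooth projective geometrically rational $K_0$-varieties
of dimension $D$ for which $X_K$ satisfies \Loc. In particular, the Question has a
negative answer for every $p$ and every finite extension $K$ of~$\Q_p(t)$.
\end{theorem}

Theorem~\ref{thmA} is deduced in section~4 from Theorem~\ref{thmC}, which also
gives the following.

\begin{theorem}\label{thmB}
Let $k$ be a field of characteristic zero, and let $(K,K_0,i)$ be one of
\[
\big(\Q_p(t),\,\Q(t),\,3\big),\qquad \big(k(\!(s)\!)(t),\,\Q(s,t),\,2\big),\qquad
\big(\Frac k[[s,x]],\,\Q(s,x),\,2\big).
\]
There are integers $c\geqslant0$ and $e\geqslant1$ with the following property. For
every sufficiently large multiple $d$ of $e$, no algorithm decides whether a
nonsingular form over $K_0$ of degree $d$ in $d^{\,i}-c$ variables has a nontrivial
zero in $K$. This remains true if one admits only forms whose hypersurface over $K$
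satisfies \Loc.
\end{theorem}

Over $\C(\!(s)\!)(t)$, every form of degree $d$ in more than $d^2$ variables has a
nontrivial zero, by \textsc{Lang} \cite{La}. So undecidability begins within a
bounded distance of the Tsen--Lang bound.

The method is to trade equations for congruences. A congruence along a segment of
Gauss valuations of $K$ can be imposed by a conic bundle, or by a hypersurface of
low degree, however complicated the equations are. It then suffices to find an
undecidable family of systems for which congruences are as hard to solve as the
equations themselves. This is Key Lemma~\ref{key}. In case \fin\ it rests on the
theorem of \textsc{Pheidas} and \textsc{Videla} for the residue field $\kappa(t)$.
In case \eqc\ we use \textsc{Denef}'s twisted elliptic curve \cite{De}, and
\textsc{Kim--Roush}'s way of obtaining multiplication from divisibility in
$\Z\times\Z$ \cite{KR1}. Substitution into normic forms is taken from \cite{La}.
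Ch\^atelet-type conic bundles were used earlier by \textsc{Poonen} \cite{Po} to
reduce Hilbert's tenth problem over number fields to smooth projective varieties.

\begin{example}
The mechanism in case \fin\ is visible on the quadric $u^2+u'^{\,2}=1+3z^2$ over
$\Q_3(t)$. At every rational point, $z$ is integral for the Gauss valuation,
because the left side has even value. Conversely, every
$z\in\Z_3[\frac1{t^2+1},\frac t{t^2+1}]$ occurs, by Fact~\ref{norms} below.
Substituting $z=G/3$ therefore expresses the congruence $G\equiv0\bmod3$, and the
resulting variety is geometrically rational for every polynomial $G$.
\end{example}

\section{Notations and Basic Facts}

\subsection{Gauss valuations and approximate points}

\begin{notrem}\label{notation}
Let $v$ be the normalized valuation of $F$. Let $R\subset\cO[[t]]$ be the
$\pi$-adic completion of $\cO[t]_{(\pi,t)}$, and $\Omega:=\Frac R$. Note that $R$
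contains the ring $\cO\langle t\rangle$ of restricted power series, hence also
$\cO[[x]]$ for $x:=\pi t$. For $0\leqslant\lambda<1$, let $v_\lambda$ be the Gauss
valuation of $\Omega$ given by
\[
v_\lambda\big(\textstyle\sum_ja_jt^j\big):=\min_j\big((1-\lambda)v(a_j)+\lambda j\big).
\]
Its valuation ring is $\cO_\lambda\supset R$, its value group is $\Gamma_\lambda$,
and $v_\lambda(\pi t)=1$. The value of a tuple is the minimum of the values of its
entries. We recall:
\begin{itemize}[leftmargin=25pt]
\item[1)] For $f\in\Omega^\times$, the function $\lambda\mapsto v_\lambda(f)$ is
continuous on $[0,1)$.
\item[2)] The valuation $v_0$ is discrete, with uniformizer $\pi$ and residue field
$\kappa(t)$.
\item[3)] If $\lambda$ is irrational, the residue field is $\kappa$, and
$v_\lambda(\pi),v_\lambda(t)$ is a $\Z$-basis of $\Gamma_\lambda$.
\item[4)] If $\lambda/(1-\lambda)=a/b>0$ in lowest terms, the residue field is the
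rational function field $\kappa(\rho)$, where $\rho$ is the residue of $t^b/\pi^a$.
\end{itemize}
For $x\in\PP^N(\Omega)=\PP^N(\cO_\lambda)$, let $x(\lambda)$ be its reduction to the
residue field of $v_\lambda$. Let $x(0^+)\in\PP^N(\kappa)$ be the specialization of
$x(0)\in\PP^N(\kappa(t))$ at $t=0$.
\end{notrem}

\begin{fact}\label{rigid}
Let $Z\subset\PP^N_\kappa$ be closed, and $\varphi:Z\to Z'$ be a morphism to a
$\kappa$-variety such that all morphisms $\PP^1_\kappa\to Z'$ are constant. Let
$x\in\PP^N(\Omega)$ satisfy $x(\lambda)\in Z$ for all $0<\lambda<1$. Then
$x(0^+)\in Z$, and $\varphi(x(\lambda))=\varphi(x(0^+))$ for all $0<\lambda<1$.
\end{fact}

\begin{proof}
Write $x=\sum_jx_jt^j$ with $x_j\in\cO^{N+1}$ not all divisible by $\pi$. Let $j_*$
be the least $j$ with $v(x_j)=0$. For $x_j\neq0$, let $\bar x_j$ be the residue of
$\pi^{-v(x_j)}x_j$. For $0<\lambda<1$, let $J(\lambda)\subset\{0,\dots,j_*\}$ be the
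set of those $j$ which minimize $v(x_j)+j\lambda/(1-\lambda)$.

Outside a finite set of values of $\lambda$, the set $J(\lambda)=\{j\}$ is a locally
constant singleton, and $x(\lambda)=[\bar x_j]$. For small $\lambda$ one has
$j=j_*$, hence $x(\lambda)=x(0^+)$. At an exceptional $\lambda$, let $j_0<j_1$ be
the least and the largest element of $J(\lambda)$. In the notation of 4) above,
\[
x(\lambda)=\Big[\textstyle\sum_{j\in J(\lambda)}\bar x_j\,\rho^{(j-j_0)/b}\Big].
\]
This point defines a morphism $\PP^1_\kappa\to Z$ which maps $0$ and $\infty$ to
$[\bar x_{j_0}]$ and $[\bar x_{j_1}]$. These are the reductions of $x$ just to the
right and just to the left of $\lambda$. The composite with $\varphi$ is constant,
and the assertion follows.
\end{proof}

\begin{definition}\label{approx}
Let $V\subset\PP^N_R$ be a closed subscheme. An \textsf{approximate point} of $V$ is
a point $x\in\PP^N(\Omega)$ whose image in $\PP^N\big(\cO_\lambda/(\pi t)^2\big)$
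lies in $V$ for every $0\leqslant\lambda<1$.
\end{definition}

If $V$ is defined by forms $g_j$ of degree $e$, the condition reads
\begin{equation}\label{ineq}
v_\lambda\big(g_j(x)\big)\geqslant e\,v_\lambda(x)+2\qquad\text{for all } j
\text{ and }\lambda.
\end{equation}
By continuity, it is enough to check \eqref{ineq} for irrational $\lambda$.

Local points will be supplied by the following two subschemes of $\PP^1_R$:
\[
W_2:\ t\,(Y^2-XY)=\pi X^2,\qquad\qquad W_3:\ \pi\,(Y^3-X^2Y)=t^2X^3.
\]
Their generic fibers are the finite \'etale schemes $T^2-T=\pi/t$ and
$T^3-T=t^2/\pi$, where $T=Y/X$. For $V\subset\PP^{N_0}_R$, set
\[
V^+:=W_2\sqcup W_3\sqcup V\subset\PP_R^{N_0+4},
\]
the three parts being embedded through the coordinates $(x_0,x_1)$, $(x_2,x_3)$ and
$(x_4,\dots,x_{N_0+4})$.

\begin{fact}\label{plus}
If $V^+$ has an approximate point, then so does $V$.
\end{fact}

\begin{proof}
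Let $x$ be an approximate point of $V^+$. Apply Fact~\ref{rigid} to the obvious map
from the closed fiber of $V^+$ to three points. It follows that $x(0^+)$ and all
$x(\lambda)$ with $\lambda>0$ lie in the same part of $V^+$. So does $x(0)$, since
it specializes to $x(0^+)$. The corresponding block of coordinates of $x$ is then
an approximate point of that part. It remains to exclude $W_2$ and $W_3$.

For $W_2$, take an irrational $\lambda>\frac12$, and normalize $v_\lambda(X,Y)=0$.
The terms $tY^2$ and $\pi X^2$ have different values, by \ref{notation},~3), and the
smaller value is $<2$. Since $v_\lambda(t)>v_\lambda(\pi)$, the term $tXY$ is zero or
has value larger than the mean of those two values. So the equation fails modulo
$(\pi t)^2$.

For $W_3$, take an irrational $\lambda<\frac13$. The values $\alpha$ of $\pi Y^3$
and $\beta$ of $t^2X^3$ are different, and the smaller one is $<2$. Since
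$v_\lambda(\pi)>2v_\lambda(t)$, the term $\pi X^2Y$ is zero or has value
$>(\alpha+2\beta)/3$. We conclude as before.
\end{proof}

\begin{fact}\label{local}
Let $K$ satisfy $(\dagger)$, and let $F'\subset K$ be a finite extension of $F$. Let
$a,b\in K$ be such that $\pi':=a^2b$ is a uniformizer of $F'$. Then for every
discrete valuation $w$ of $K$, one of the polynomials $T^2-T-a$, $T^3-T-b$ has a
root in $K_w$.
\end{fact}

\begin{proof}
Let $(A,\mathfrak m)$ be the valuation ring of $F'$, or the ring $\cO[[x]]$ in the
second case of $(\dagger)$. The group $1+\mathfrak m$ is $\ell$-divisible for primes
$\ell\neq\operatorname{char}\kappa$, so $w$ vanishes on it. Hence
$w\geqslant0$ on $\mathfrak m$. For $f\in A$, all $f^n\pi$ lie in $\mathfrak m$, so
$w\geqslant 0$ on $A$.

If $w(\pi')>0$, then $w(a)>0$ or $w(b)>0$, and Hensel's Lemma applies at $T=0$.
Otherwise $w$ is trivial on $F'$, and its residue field is finite over $F'$. The
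latter is clear for function fields of curves. In the second case of $(\dagger)$ it
follows from Weierstrass preparation, because the center of $w$ on $\cO[[x]]$ is a
nonzero prime not containing $\pi$. So $K_w$ is henselian for the composite $w'$ of
$w$ with the valuation of its residue field. Since $w'(\pi')>0$, we conclude as
before.
\end{proof}

\subsection{Finite residue fields}

Suppose that we are in case \fin, with $p=\operatorname{char}\kappa$.

\begin{fact}[\textsc{Pheidas}, \textsc{Videla}]\label{PV}
Let $S$ be a recursively enumerable set of positive integers. There are finitely
many $h_j\in\kappa[t][u,x_1,\dots,x_m]$ such that $n\in S$ iff the equations
$h_j(t^n,x_1,\dots,x_m)=0$ have a common solution in $\kappa(t)$.
\end{fact}

\begin{proof}
By \cite{Ph2} for odd $p$ and \cite{Vi} for $p=2$, the relations
$\operatorname{ord}_t(x)\geqslant0$ and ``$y=x^{p^\nu}$ for some $\nu\geqslant0$''
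are diophantine over $\kappa(t)$. Write $a\,|_p\,b$ if $b=p^\nu a$ for some
$\nu\geqslant0$. Then $\operatorname{ord}_t$ gives a diophantine interpretation of
$(\N;0,1,+,|_p)$ in $\kappa(t)$. Multiplication is existentially definable in this
structure by \cite{Ph1}, hence so is $S$ by \cite{Ma}.
\end{proof}

Fix a monic quadratic $\Delta\in\cO[t]$ with irreducible reduction $\bar\Delta$. The
form $\Nm(u,u'):=u'^{\,2}\Delta(u/u')$ is the norm form of the unramified quadratic
extension $F_2|F$. Its reduction has no nontrivial zero over $\kappa(t)$. Set
\[
B:=\big\{f/\Delta^m \ \big|\ m\geqslant0,\ f\in\cO[t],\ \deg f\leqslant2m\big\}\subset R.
\]
Then $\bar B:=B/\pi B\subset\kappa(t)$ is the ring of functions on $\PP^1_\kappa$
which are regular outside the closed point $\bar\Delta=0$. It is a Dedekind domain
with fraction field $\kappa(t)$.

\begin{fact}\label{norms}
Every element of $1+\pi B$ is a value of $\Nm$ over $F(t)$.
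\end{fact}

\begin{proof}
Such an element is $f/\Delta^m$, with $f\equiv\Delta^m\bmod\pi$ and $\deg f=2m$.
Over the residue field of $F_2$, the polynomial $\bar\Delta^m$ is the product of two
coprime conjugate monic factors. By Hensel's Lemma, including its uniqueness part,
$f=c\,f_1f_2$ with $f_1,f_2\in F_2[t]$ monic and conjugate, and $c\in\cO^\times$.
Units are norms from $F_2$, and $\Delta$ is a norm from $F_2(t)$.
\end{proof}

The next fact is a version of a standard device for expressing inequations.

\begin{fact}\label{nonzero}
There is $\Lambda\in\bar B[T]$ which has no root in $\kappa(t)$, but has a root
modulo every nonzero ideal of $\bar B$.
\end{fact}

\begin{proof}
Set $\delta:=1/\bar\Delta$, and let $\Lambda$ be the product of the polynomials
$T^p-T-a\delta-b\delta^{p+1}$ over all nonzero $(a,b)\in\F_p^2$. Each
$a\delta+b\delta^{p+1}$ has a pole of order prime to $p$, so $\Lambda$ has no root
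in $\kappa(t)$. Let $\mathfrak q\subset\bar B$ be maximal. The trace of
$a\delta+b\delta^{p+1}$ from $\bar B/\mathfrak q$ to $\F_p$ is linear in $(a,b)$,
so it vanishes for some $(a,b)\neq0$. The corresponding factor has a simple root
modulo $\mathfrak q$, hence a root modulo each power of $\mathfrak q$. Now apply the
Chinese Remainder Theorem.
\end{proof}

\subsection{Residue characteristic zero}

Suppose that we are in case \eqc. Fix an elliptic curve $E:y^2=f(x)$ over $\Q$
without complex multiplication, with $\Z$-independent points $P_0,P_1\in E(\Q)$. The
curve of conductor $389$ and rank two will do. Let $\xi:E\to\PP^1$ be the
$x$-coordinate. Let $U\subset E\times\A^1$ be the open set of pairs $(P,t)$ with
$P\neq0$ and $f(\xi(P)+t)\neq0$. Consider the family of elliptic curves
\[
C\to U,\qquad f\big(\xi(P)+t\big)\,y^2=f(x),
\]
and denote its $x$-coordinate again by $\xi:C\to\PP^1$. For
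$P\in E(\kappa)\setminus E[2]$ we get a curve $C_P$ over $\kappa(t)$, with good
reduction $C_{P,0}$ at $t=0$.

\begin{fact}[cf.\ \textsc{Denef} \cite{De}]\label{twist}
Let $P\in E(\kappa)\setminus E[2]$. The values at $t=0$ of the functions $\xi(M)$,
$M\in C_P(\kappa(t))$, are precisely the points $\xi(mP+T)$ with $m\in\Z$ and
$T\in E(\kappa)[2]$.
\end{fact}

\begin{proof}
Set $\mu:=\xi(P)+t$ and $\nu^2=f(\mu)$, so that $\kappa(\mu,\nu)=\kappa(E)$. The map
$(x,y)\mapsto(x,\nu y)$ identifies the points $M\in C_P(\kappa(t))$ with the
$\kappa$-morphisms $\psi:E\to E$ which commute with $-1$, and $\xi(M)=\xi\circ\psi$.
Since $\operatorname{End}(E)=\Z$, these morphisms are the maps $[m]+T$ with $2T=0$.
Finally, $P$ lies above $t=0$.
\end{proof}

\begin{fact}\label{conic}
For $h\in t\,\kappa[t]_{(t)}$, the conic $X^2=t(t-\pi)Y^2+\pi(\pi+h^2)Z^2$ has an
$F(t)$-point.
\end{fact}

\begin{proof}
Its Brauer class is $(a,b)$, with $a=1-\pi/t$ and $b=1+h^2/\pi$. Let $\theta$ be a
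closed point of $\PP^1_F$. If $|\theta|>|\pi|$ or $\theta=\infty$, then $a(\theta)$
is a principal unit of $F(\theta)$. If $|\theta|\leqslant|\pi|$, then
$|h(\theta)|\leqslant|\pi|$, so $b(\theta)$ is a principal unit. Principal units are
squares, so $(a,b)$ splits over the completion of $F(t)$ at every $\theta$. By
Faddeev's exact sequence (\cite{GS}, \S6.4), a class without residues comes from
$\operatorname{Br}(F)$. As $\operatorname{Br}(F)$ injects into
$\operatorname{Br}F(\!(t)\!)$, the class is zero.
\end{proof}

\section{Proof of (a Refinement of) Theorem~\ref{thmB}}

\subsection{The refinement and its reduction to the Key Lemma}

From now on $S$ is a fixed recursively enumerable set of positive integers.

\begin{theorem}\label{thmC}
There are a finitely generated subfield $K_0\subset F(t)$ containing $\pi,t$, and a
computable sequence $(X_n)_{n\geqslant1}$ of smooth projective $K_0$-varieties, such
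that:
\begin{itemize}[leftmargin=25pt]
\item[{\rm1)}] For every field $F(t)\subset K\subset\Omega$, one has
$X_n(K)\neq\varnothing$ iff $n\in S$.
\item[{\rm2)}] The generic fibers of $W_2$ and $W_3$ admit $K_0$-morphisms to every
$X_n$.
\end{itemize}
One can take $K_0=\Q(t)$ if $F=\Q_p$, $\pi=p$, and $K_0=\Q(\pi,t)$ in case \eqc. The
sequence can be chosen of either of the following kinds:
\begin{itemize}[leftmargin=25pt]
\item[{\rm a)}] The $X_n$ have a fixed dimension, and are rational over
$K_0(\sqrt\pi)$.
\item[{\rm b)}] The $X_n$ are hypersurfaces given by forms of degree $d$ in
$d^{\,i}-c$ variables. Here $i=3$ in case \fin\ and $i=2$ in case \eqc, the integers
$c\geqslant0$, $e\geqslant1$ depend only on $F$ and $S$, and $d$ is any sufficiently
large multiple of $e$.
\end{itemize}
\end{theorem}

Theorem~\ref{thmB} follows from~b) by taking $S$ non-recursive. Indeed, the three
fields considered there lie between $F(t)$ and $\Omega$, where $F=\Q_p$ or
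$F=k(\!(s)\!)$, and $t=x/s$ in the last case. By~2), $X_n$ has zero-cycles of degrees
$2$ and $3$. It has points in all completions by~2) and Fact~\ref{local}, applied to
$a=\pi/t$ and $b=t^2/\pi$.

We derive Theorem~\ref{thmC} from the following.

\begin{keylemma}\label{key}
There are $K_0$ as in Theorem~\ref{thmC} and closed subschemes
$V_n\subset\PP^{N_0}_R$, $n\geqslant1$, such that:
\begin{itemize}[leftmargin=25pt]
\item[{\rm1)}] $V_n$ is defined by forms with coefficients in $K_0\cap R$, computable
from $n$. The integer $N_0$, the number of forms and their degrees do not depend
on $n$.
\item[{\rm2)}] If $n\in S$, then $V_n$ has an $F(t)$-point.
\item[{\rm3)}] If $V_n$ has an approximate point, then $n\in S$.
\end{itemize}
\end{keylemma}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Set $N:=N_0+4$. The scheme $V_n^+\subset\PP^N_R$ is defined by the equations of its
three parts, together with the products of coordinates from different blocks. After
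multiplying these by monomials and adding zero forms, we get defining forms
$g_0,\dots,g_{r-1}$ of one degree $e$, where $e$ and $r>N$ do not depend on $n$. By
Fact~\ref{plus} and the Key Lemma, it suffices to construct $X_n$ satisfying~2) and:
\begin{itemize}[leftmargin=30pt]
\item[i)] If $V_n$ has an $F(t)$-point, then so does $X_n$.
\item[ii)] If $X_n$ has an $\Omega$-point, then some $x\in\PP^N(\Omega)$ satisfies
\eqref{ineq} for all irrational $\lambda$.
\end{itemize}
In the rest of this proof $\lambda$ is irrational. We use \ref{notation},~3)
repeatedly, to see that the nonzero terms of a sum have distinct values.

\smallskip
To a): Consider the forms
\[
\Phi:=\sum_{j=0}^{r-1}\pi^jg_j^{\,r},\qquad \Psi:=\sum_{j=0}^N\pi^jx_j^{er},\qquad
\Pi:=(\pi t)^{6r}\Psi^2+t\,\Phi^2 .
\]
Let $X'_n\to\PP^N_{K_0}$ be the projective conic bundle $Y^2-\pi Z^2=\Pi(x)\,T^2$.
It is geometrically integral, smooth above $\Pi\ne0$, and rational over
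$K_0(\sqrt\pi)$. Let $X_n\to X'_n$ be its canonical desingularization \cite{BM}.
This is projective, computable, and an isomorphism above the smooth locus.

At a point $x$ of the generic fiber of $V_n^+$ with $\Psi(x)\neq0$, the value
$\Pi(x)$ is a nonzero square. So $x$ lifts to the smooth locus of $X'_n$, and then
to $X_n$. Since $er>N$, the form $\Psi$ has no nontrivial zero over $\Omega$, which
gives~i). On the two lines containing $W_2$ and $W_3$, the zeros of $\Psi$ are
algebraic over $F$, whereas the points of the generic fibers of $W_2$ and $W_3$ are
not. This gives~2).

For ii), take an $\Omega$-point of $X_n$, with image $x\in\PP^N(\Omega)$. As $\pi$ is
not a square, $T\neq0$, and therefore $\Pi(x)$ is a norm from $\Omega(\sqrt\pi)$. The
value of a nonzero norm is congruent to $0$ or $v_\lambda(\pi)$ modulo
$2\Gamma_\lambda$. The first term of $\Pi(x)$ is nonzero with value in
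$2\Gamma_\lambda$. The second is zero or has value congruent to $v_\lambda(t)$. Hence
the first term has the smaller value. Normalizing $v_\lambda(x)=0$, we get
$v_\lambda(\Phi(x))>3r-1$. The nonzero terms of $\Phi(x)$ have distinct values, so
$r\,v_\lambda(g_j(x))>3r-1-j\geqslant2r$ for all $j$. This is \eqref{ineq}.

\smallskip
To b): For $m\geqslant1$, set $\Nm_m(z):=z^m$ in case \eqc. In case \fin, let $\Nm_m$
be a lift to $\cO\cap K_0$ of the norm form, in $m$ variables, of the extension of
$\kappa$ of degree $m$. (The field $K_0$ constructed below contains representatives
of $\kappa$.) With disjoint sets of variables $z_{ab}$, the form
\[
\Theta_m:=\sum_{0\leqslant a,b<m}\pi^at^b\,\Nm_m(z_{ab})
\]
has degree $m$ and $m^i$ variables. For every nonzero tuple $z$ over $\Omega$,
\begin{equation}\label{normic}
m\,v_\lambda(z)\ \leqslant\ v_\lambda\big(\Theta_m(z)\big)\ <\ m\,v_\lambda(z)+m .
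\end{equation}
Let $d=em$, with $m$ so large that $l:=m^i-r>N$. Let $y=(y^{(1)},\dots,y^{(l)})$
consist of $l$ blocks of $e^i$ new variables, and set
\[
\Phi(x,y):=\Theta_m\big(g_0(x),\dots,g_{r-1}(x),\,
\Theta_e(y^{(1)}),\dots,\Theta_e(y^{(l)})\big).
\]
This form has degree $d$ and $d^{\,i}-c$ variables, where $c:=re^i-N-1\geqslant0$.
Number the new variables $y_0,y_1,\dots$, and set
\[
H:=\sum_{j=0}^Nx_j^{d-1}y_j+\sum_jy_j^d .
\]
The form $H$ is nonsingular, being a sum of nonsingular forms in disjoint sets of
variables. Hence the discriminant of $\Phi+a(\pi t)^{4d}H$ is a nonzero polynomial in
$a$. Take the least positive integer $a$ at which it does not vanish, and let $X_n$
be the hypersurface $\Phi+a(\pi t)^{4d}H=0$.

The section of $X_n$ by $y=0$ contains the generic fiber of $V_n^+$, which gives i)
and~2). For ii), let $(x,y)$ be an $\Omega$-point, normalized by $v_\lambda(x,y)=0$.
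Then $v_\lambda(\Phi(x,y))\geqslant4d$. By \eqref{normic}, every argument of
$\Theta_m$ has value $>4e-1$. Applying \eqref{normic} to $\Theta_e$ gives
$v_\lambda(y)>0$. Therefore $v_\lambda(x)=0$, so that $x\ne0$, and \eqref{ineq} holds.
\end{proof}

\subsection{Proof of the Key Lemma~\ref{key}}

\subsubsection{The case \fin}

Take the $h_j$ of Fact~\ref{PV}, of degrees $\leqslant\varepsilon_0$ in
$x_1,\dots,x_m$, and $\Lambda$ as in Fact~\ref{nonzero}. Consider the following system
in the unknowns $z=(z_0,\dots,z_{m+2})$:
\[
z_0^{\varepsilon_0}\,h_j(t^n,z_1/z_0,\dots,z_m/z_0)=0\quad\text{for all }j,\qquad
z_0z_{m+1}=\Lambda(z_{m+2}).
\leqno{(\Sigma_n)}
\]
It has the following two properties:
\begin{itemize}[leftmargin=20pt]
\item[-] If $n\in S$, then $(\Sigma_n)$ has a solution in $\bar B$. Indeed, take for
$z_0\neq0$ a common denominator of a solution of the $h_j$, and for $z_{m+2}$ a root
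of $\Lambda$ modulo $z_0$.
\item[-] If $(\Sigma_n)$ has a solution in $\kappa(t)$, then $n\in S$. Indeed,
$\Lambda(z_{m+2})\neq0$ forces $z_0\neq0$.
\end{itemize}
After division by a power of $\bar\Delta$, the equations of $(\Sigma_n)$ have
coefficients in $\bar B$. Lift them to polynomials $G_j\in B[z]$, using a fixed set of
representatives of $\kappa$ in $\cO$. Their degrees are bounded by some
$\varepsilon\geqslant1$ independent of $n$. Let $K_0$ be generated by these
representatives, the coefficients of $\Delta$, and $\pi,t$. For $F=\Q_p$ all the
constants can be taken in $\Z$.

The scheme $V_n$ lies in the projective space with the following coordinates: $w$,
the $z_l$, one $y_j$ for each $G_j$, and a pair $u_\zeta,u'_\zeta$ for each $\zeta$
among the $z_l$ and $y_j$. Its equations are
\[
w^\varepsilon G_j(z/w)=\pi\,y_j\,w^{\varepsilon-1}\quad\text{for all }j,\qquad
\Nm(u_\zeta,u'_\zeta)=w^2+\pi\zeta^2\quad\text{for all }\zeta .
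\]
Assertion 1) is clear.

\smallskip
To 2): Lift a solution of $(\Sigma_n)$ in $\bar B$ to a tuple $z$ over $B$. Set $w:=1$
and $y_j:=G_j(z)/\pi\in B$. The remaining equations are solvable over $F(t)$ by
Fact~\ref{norms}.

\smallskip
To 3): An approximate point gives a solution modulo $\pi^2$ in the discrete valuation
ring $\cO_0$, with at least one coordinate a unit. Suppose that $\pi\mid w$. Then
$\pi\mid\Nm(u_\zeta,u'_\zeta)$, so $\pi$ divides $u_\zeta$ and $u'_\zeta$. It follows
that $\pi^2\mid\pi\zeta^2$, hence $\pi\mid\zeta$, for every $\zeta$. Then no coordinate
is a unit, a contradiction. So $w$ is a unit, and the residue of $z/w$ solves
$(\Sigma_n)$ in $\kappa(t)$. Hence $n\in S$.\qed

\subsubsection{The case \eqc}

All schemes below are defined over $\Q[\pi,t]\subset R$, and $K_0:=\Q(\pi,t)$. We
first build a projective scheme $\mathcal G$ over $E\times E\times\Spec\Q[\pi,t]$
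which tests whether $Q\in\Z P$.

Let $\bar C\subset E\times\A^1\times\PP^2\times\PP^1$ be the closure of the graph of
$\xi$ on $C$. It is projective over $E\times\A^1$, and equal to $C$ above $U$. Denote
the points of $\bar C\times E$ by $(P,t,M,Q)$, and write
\[
\xi(M)=(w_0:w_1),\qquad\xi(Q)=(q_0:q_1),\qquad h:=w_0q_1-w_1q_0,
\]
where $\infty=(1:0)$. Let $\mathcal G$ be the projective conic bundle over
$\bar C\times E\times\Spec\Q[\pi]$ given by
\begin{equation}\label{test}
X^2=t(t-\pi)\,Y^2+\pi\,\big(\pi w_1^2q_1^2+h^2\big)\,Z^2 .
\end{equation}

Next, by \cite{Ma} there is a finite system of equations in $z_1,\dots,z_m$, each of
the shape $z_a=1$, $z_a+z_b=z_l$ or $z_az_b=z_l$, which has an integer solution with
$z_1=n$ iff $n\in S$. Let $(A_a,A'_a)_{1\leqslant a\leqslant m}$ be the coordinates on
$E^{2m}$. Let $\mathcal Y\subset E^{2m}$ be defined by $A_a=P_0$ for each equation
$z_a=1$, and by $A_a+A_b=A_l$ for each equation $z_a+z_b=z_l$. Consider the following
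morphisms $(P,Q):\mathcal Y\to E\times E$:
\begin{itemize}[leftmargin=35pt]
\item[(I)] $(P_0,\,A_a)$, \ $(P_1,\,A'_a)$ \ and \ $(P_0+P_1,\,A_a+A'_a)$, \ for each $a$.
\item[(II)] $(A_a+P_1,\,A_l+A'_b)$, \ for each equation $z_az_b=z_l$.
\end{itemize}
Let $V$ be the fiber product, over $\mathcal Y\times\Spec\Q[\pi,t]$, of the pullbacks
of $\mathcal G$ under all these morphisms. Through $A_1$, the scheme $V$ is projective
over $E\times\Spec\Q[\pi,t]$. Fix a projective embedding and equations for it above the
affine scheme $(E\setminus0)\times\Spec\Q[\pi,t]$. Let $V_n$ be the fiber $A_1=nP_0$,
viewed over $R$. Then assertion~1) holds.

\smallskip
To 2): Given an integer solution $(z_a)_a$ with $z_1=n$, set $A_a:=z_aP_0$ and
$A'_a:=z_aP_1$. For each pair in (I) and (II), the point $P$ has infinite order and
$Q\in\Z P$. We need an $F(t)$-point of $\mathcal G$ above $(P,Q)$. If $Q=0$, take $M=0$.
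Then $w_1=q_1=h=0$, and $(0:0:1)$ solves \eqref{test}. If $Q\neq0$, Fact~\ref{twist}
gives $M\in C_P(\kappa(t))$ such that $h=\xi(M)-\xi(Q)$ vanishes at $t=0$, where we
take $w_1=q_1=1$. Then \eqref{test} is solvable over $F(t)$ by Fact~\ref{conic}.

\smallskip
To 3): Let $x$ be an approximate point of $V_n$. For $0<\lambda<1$, the point
$x(\lambda)$ lies in the closed fiber $\bar V_n$, given by $\pi=t=0$. Apply
Fact~\ref{rigid} to $\bar V_n\to E^{2m}$. It shows that all these points, and
$x(0^+)$, have the same image $(A_a,A'_a)_a\in\mathcal Y(\kappa)$. The point $x(0)$
has this image as well, because $E(\kappa(t))=E(\kappa)$.

\smallskip\noindent
{\bf Claim.} {\it Let $(P,Q)\in E(\kappa)^2$ be the value at $(A_a,A'_a)_a$ of one of
the pairs in {\rm(I)} or {\rm(II)}. If $P\notin E[2]$, then $Q\in\Z P+E[2]$.}
\smallskip

To prove the Claim, let $M(\lambda)$ denote the $M$-coordinate of $x(\lambda)$ in the
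copy of $\mathcal G$ belonging to this pair. Then $M(0)\in C_P(\kappa(t))$, and its
specialization at $t=0$ is $M(0^+)$. By Fact~\ref{twist},
\[
\xi\big(M(0^+)\big)\in\xi\big(\Z P+E[2]\big).
\]
The fiber of $\bar V_n$ above $(A_a,A'_a)_a$ maps by $M$ to the elliptic curve
$C_{P,0}$. A second application of Fact~\ref{rigid} gives $M(\lambda)=M(0^+)$ for all
$0<\lambda<1$.

Now fix an irrational $\lambda>\frac12$. The point $x$ gives a point of $\mathcal G$
over the local ring $\cO_\lambda/(\pi t)^2$. Represent $(w_0:w_1)$, $(q_0:q_1)$ and
$(X:Y:Z)$ by tuples of value zero over $\cO_\lambda$. Then \eqref{test} holds modulo
$(\pi t)^2$. Suppose that $h$ is a unit. Since $v_\lambda(t)>v_\lambda(\pi)>0$, the
three terms of \eqref{test} have the values
\[
2v_\lambda(X),\qquad v_\lambda(\pi)+v_\lambda(t)+2v_\lambda(Y),\qquad
v_\lambda(\pi)+2v_\lambda(Z).
\]
Those which are finite are distinct modulo $2\Gamma_\lambda$, and the least one is at
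most $1$. This contradicts the congruence. So $h$ is not a unit, which means that
$\xi(Q)=\xi(M(\lambda))=\xi(M(0^+))$. The Claim follows.

\smallskip
Write $\equiv$ for equality in $E(\kappa)$ modulo torsion. The Claim applies to all
pairs in (I). The first two kinds give integers $z_a,z'_a$ with $A_a\equiv z_aP_0$ and
$A'_a\equiv z'_aP_1$. The third gives $z_a=z'_a$, as $P_0,P_1$ are independent. In
particular $A_a+P_1$ has infinite order, so the Claim applies to (II) as well. It
gives an integer $\nu$ with
\[
z_lP_0+z_bP_1\equiv\nu\,(z_aP_0+P_1).
\]
Hence $\nu=z_b$ and $z_l=z_az_b$. The other equations of the system hold by the
definition of $\mathcal Y$, and $z_1=n$ because $A_1=nP_0$. Therefore $n\in S$.\qed

\subsection{Final Remarks}

If $S$ is not recursive, the set of $n$ with $X_n(K)=\varnothing$ is not recursively
enumerable. So no obstruction whose presence can be confirmed by a finite computation
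accounts for all these failures of the local-global principle.

The dimension of the $X_n$ is large, and the method says nothing about surfaces. It
also leaves the field $\C(s,t)$ untouched, since Fact~\ref{conic} uses that $F$ is
henselian.

\section{Proof of Theorem~\ref{thmA}}

It remains to pass from the fields of Theorem~\ref{thmC} to arbitrary $K$ satisfying
$(\dagger)$.

\begin{fact}\label{embed}
Let $K$ satisfy $(\dagger)$. There are finite extensions $K'|K$ and $F'|F$, and
$t'\in K'$, such that $F'(t')\subset K'\subset\Omega'$. Here $\Omega'$ is the field
attached to $F'$ and $t'$ in Notations/Remarks~\ref{notation}.
\end{fact}

\begin{proof}
Let $A$ be $\cO[t]$, respectively $\cO[[x]]$ with $x=\pi t$. Then
$A\subset\cO\langle t\rangle$ and $F(t)\subset\Frac A$. Write $K=\Frac(A)(z)$, where
the monic minimal polynomial $\mu(t,Z)$ of $z$ has coefficients in $A$. Its
discriminant is a nonzero element of $\cO\langle t\rangle$, so it has only finitely
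many zeros in $\cO$. Choose $a\in\cO$ which is not one of them, and a finite extension
$F'|F$ in which $\mu(a,Z)$ has a root.

By the implicit function theorem, this root extends to a root of $\mu(t,Z)$ in
$F'[[t-a]]$ with positive radius of convergence. Set $t=a+\pi^\nu t'$ with $\nu$ large.
Then that root lies in $\cO_{F'}\langle t'\rangle[1/\pi]\subset\Omega'$. The
substitution $\cO\langle t\rangle\to\cO_{F'}\langle t'\rangle$ is injective, so we
obtain an embedding $K\subset\Omega'$. Take $K':=KF'$.
\end{proof}

Let $S$ be recursively enumerable but not recursive, and let $K',F',t'$ be as in
Fact~\ref{embed}. Apply Theorem~\ref{thmC},~a) to $F'$, a uniformizer $\pi'$ of $F'$,
and $t'$. This gives varieties $X_n$ over a finitely generated subfield of $K'$. Write
$K'=K(\alpha)$ and $\delta:=[K':K]$. Choose a finitely generated $K_0\subset K$ so
large that $K'_0:=K_0(\alpha)$ has degree $\delta$ over $K_0$ and contains that
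subfield. Consider the Weil restrictions
\[
Y_n:=\operatorname{Res}_{K'_0|K_0}\big(X_{n,K'_0}\big).
\]
They form a computable sequence. Geometrically, $Y_n$ is a product of $\delta$
conjugates of $X_n$. So it is smooth, projective and geometrically rational, of a
dimension $D$ which does not depend on $n$. Further, one has:
\begin{itemize}[leftmargin=25pt]
\item[a)] $Y_n(K)=X_n(K')$, and this set is non-empty iff $n\in S$.
\item[b)] For every discrete valuation $w$ of $K$, one has
$Y_n(K_w)=\prod_{w'|w}X_n(K'_{w'})$. This set is non-empty by
Theorem~\ref{thmC},~2) and Fact~\ref{local}, applied to $K'$ with $a=\pi'/t'$ and
$b=t'^{\,2}/\pi'$.
\item[c)] The Weil restrictions of the generic fibers of $W_2$ and $W_3$ are finite
\'etale of degrees $2^\delta$ and $3^\delta$, and they map to $Y_n$. So $Y_n$ has a
zero-cycle of degree one.
\end{itemize}
Thus every $(Y_n)_K$ satisfies \Loc, and an algorithm as in Theorem~\ref{thmA} would
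decide membership in $S$. This proves Theorem~\ref{thmA}.\qed

\end{document}
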